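\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\Sbar}{\overline{S}}
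\newcommand{\Uhat}{\widehat{U}}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Tropical intersection theory on reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We tropicalize a connected reductive group $G$ in characteristic zero with respect to its generalized minors. The result is a finite balanced fan of dimension $\dim G$. It lies between the two candidates proposed by Coles and Ulirsch, the building and the Weyl chamber.

We prove that this fan carries an intersection product. For two subvarieties of $G$ of arbitrary dimensions over the field of Puiseux series, the product of their tropicalizations is the tropicalization of their intersection after a generic two-sided translation. As a consequence, the ring of conditions of $G$ is a ring of tropical cycles. The group law and all homomorphisms of reductive groups tropicalize as well. Finally, over an uncountable field, a homogeneous space admits a tropical intersection theory of this kind if and only if it is spherical.
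\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, let $K=k\{\!\{t\}\!\}$ be the field of Puiseux series, and let $\calO$ be its valuation ring. Let $T$ be an algebraic torus over $k$ with cocharacter lattice $N$. Two facts make $T^{\trop}=N_\R$ a useful replacement for $T$. First, every subvariety $Y\subseteq T_K$ has a tropicalization $\Trop(Y)$, which is a balanced weighted polyhedral complex of dimension $\dim Y$. Second, these complexes can be intersected. For a generic translation $g$ we have
\begin{equation}\label{eq_torus}
\Trop(Y\cap gZ)=\pr_{1*}\big(\Delta\cdot(\Trop(Y)\times\Trop(Z))\big),
\end{equation}
where $\Delta$ is the diagonal of $N_\R\times N_\R$ and the dot is stable intersection (see \cite{FS,AR,OP} and \cite[Section 3.6]{MS}). Formula \eqref{eq_torus} contains Bernstein's theorem, and it identifies the ring of conditions of $T$ with the ring of tropical fans.

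Coles and Ulirsch \cite{CU} ask what should take the place of $T^{\trop}$ for a connected reductive group $G$. They compare two candidates: the extended affine building, and the Weyl chamber $\calV$, which is the target of the spherical tropicalization of Tevelev and Vogiannou \cite{TV}. Neither has the two properties above. The building is in general not a finite complex, and its tropicalization map is defined only on a part of $G^{\mathrm{an}}$. The Weyl chamber is too small: all curves and all surfaces in $\SL_2$ that are defined over $k$ have the same image in it.

In this article we show that a third candidate has both properties.

\subsection*{The fan of generalized minors}
Fix opposite Borel subgroups $B$ and $B^-$ of $G$, with common maximal torus $T$ and Weyl group $W$. Set
\[
G^\circ=\bigcap_{u,v\in W}uB^-Bv^{-1}.
\]
This is the locus where no generalized minor vanishes. It is very affine, that is, closed in its intrinsic torus. We define $G^{\trop}$ to be its tropicalization in the usual sense. So $G^{\trop}$ is a finite balanced fan of pure dimension $\dim G$ in the vector space
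\[
E_G=\Hom\big(k[G^\circ]^\times/k^\times,\R\big).
\]
For a subvariety $Y\subseteq G_K$ that meets $G^\circ$, we write $\Trop(Y)\subseteq G^{\trop}$ for the tropical cycle of $Y\cap G^\circ$.

When $G$ is a torus we recover $N_\R$. When $G=\GL_n$ we obtain a tropical Grassmannian, whose points are valuated bimatroids. The two candidates of \cite{CU} are related to this one by maps
\[
(\text{building of }G)\longrightarrow G^{\trop}\longrightarrow\calV,
\]
which we describe in Section \ref{subsec_minors}.

\subsection*{The intersection product}
A \emph{generic} element of a connected algebraic group is a geometric generic point. It is defined over an algebraically closed extension $k'$ of $k$, and we then tropicalize over $k'\{\!\{t\}\!\}$. Several generic elements are always taken to be independent. If $k$ is uncountable, one may equally use very general $k$-points. In the language of \cite{CU}, we translate by the Shilov point of $G^\beth$.

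\begin{maintheorem}\label{thm_A}
Let $G$ be a connected reductive group over $k$. There is a tropical fan cycle $\Delta_G$ of codimension $\dim G$ in $E_G\times E_G$, with rational weights, that has the following property. For all subvarieties $Y,Z\subseteq G_K$ meeting $G^\circ$ and generic $g,h\in G$,
\[
\Trop(Y\cap gZh)=\pr_{1*}\big(\Delta_G\cdot(\Trop(Y)\times\Trop(Z))\big).
\]
\end{maintheorem}

We abbreviate the right-hand side by $\Trop(Y)\cdot_G\Trop(Z)$. It involves only the ordinary stable intersection in a vector space. Note that $Y$ and $Z$ need not be in general position, and that they may have any dimensions and any singularities.

Formula \eqref{eq_torus} is plausible from the outset, because translating by an element of valuation zero does not change a tropicalization. In a non-abelian group, translation does not even preserve $G^\circ$, and $\Trop(gZh)$ usually differs from $\Trop(Z)$. The case $Y=G$ of Theorem \ref{thm_A} says that the first is nevertheless determined by the second:
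\[
\Trop^{\mathrm{gen}}(Z):=\Trop(gZh)=G^{\trop}\cdot_G\Trop(Z).
\]

De Concini and Procesi \cite{DP} call two cycles on $G$ equivalent if they have the same intersection numbers with general translates of all subvarieties. The equivalence classes form the \emph{ring of conditions} $C^*(G)$.

\begin{maincorollary}\label{cor_B}
The map $Z\mapsto\Trop^{\mathrm{gen}}(Z)$ is an isomorphism from $C^*(G)$ onto a ring of tropical fan cycles in $G^{\trop}$, with product $\cdot_G$. If $Y$ and $Z$ meet $G^\circ$ and have complementary dimensions, then $Y\cap gZh$ consists of exactly $\deg\big(\Trop(Y)\cdot_G\Trop(Z)\big)$ points for generic $g$ and $h$.
\end{maincorollary}

\subsection*{The group law}
Multiplication in a torus tropicalizes to the Minkowski sum of tropical cycles, and homomorphisms of tori tropicalize to linear maps \cite{ST}. For reductive groups both become tropical correspondences. Below, the image of a variety under a morphism is understood as a cycle. It is the closure of the image, multiplied by the degree, and it is zero if the dimension drops.

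\begin{maintheorem}\label{thm_C}
\begin{enumerate}[(i)]
\item There is a tropical fan cycle $M_G$ in $E_G^3$ with the following property. For subvarieties $Y,Z\subseteq G_K$ meeting $G^\circ$ and generic $g_1,g_2,g_3\in G$, the image of $Y\times Z$ under $(y,z)\mapsto g_1yg_2zg_3$ has tropicalization
\[
\pr_{3*}\big(M_G\cdot(\Trop(Y)\times\Trop(Z)\times G^{\trop})\big).
\]
\item For every homomorphism $\xi\colon G_1\to G_2$ of connected reductive groups there is a tropical fan cycle $C_\xi$ in $E_{G_1}\times E_{G_2}$ with the following property. For every subvariety $Y\subseteq (G_1)_K$ meeting $G_1^\circ$ and generic $g,h\in G_2$, the image of $Y$ under $y\mapsto g\xi(y)h$ has tropicalization
\[
\pr_{2*}\big(C_\xi\cdot(\Trop(Y)\times G_2^{\trop})\big).
\]
\end{enumerate}
\end{maintheorem}

\subsection*{Spherical varieties}
The group $G$ is a spherical homogeneous space for $G\times G$. It turns out that sphericity is exactly the condition under which a result like Theorem \ref{thm_A} can hold.

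\begin{maintheorem}\label{thm_D}
Let $X$ be a homogeneous space for a connected reductive group $H$ over $k$. Consider the following statements.
\begin{enumerate}[(i)]
\item The variety $X$ is spherical.
\item There are a dense very affine open subset $U\subseteq X$ and a tropical cycle $\Delta_X$ such that, tropicalizing with respect to $U$, we have
\[
\Trop(Y\cap gZ)=\pr_{1*}\big(\Delta_X\cdot(\Trop(Y)\times\Trop(Z))\big)
\]
for all subvarieties $Y,Z\subseteq X_K$ meeting $U$ and generic $g\in H$.
\end{enumerate}
Then (i) implies (ii). If $k$ is uncountable, then (ii) implies (i).
\end{maintheorem}

\subsection*{Idea of the proof}
The intersection theory of $G$ takes place on the infinite tower of its toroidal compactifications. Their Chow rings are in general not generated by divisors, because the boundary strata fiber over partial flag varieties. We show that every class on every member of this tower nevertheless becomes the restriction of a toric class on a suitable tropical compactification of the one variety $G^\circ$ (Proposition \ref{prop_toric}).

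The reason is the following. On each cone of $G^{\trop}$, some generalized minor has minimal valuation. Its columns and rows define full flags that refine the two partial flags attached to the boundary, and the line bundles of these full flags are generated by minors. The choices made on different cones are not compatible. They need not be, since we first break each class into pieces supported on single toric strata. We then apply this to the class of the diagonal in $G\times G$.

\subsection*{Earlier work}
For hypersurfaces that are general in their linear systems, the count in Corollary \ref{cor_B} is given by the formulas of Kazarnovskii \cite{Kaz} and Brion \cite{Brion}. Rings of conditions can be computed from the cohomology of compactifications \cite{DP,BDP}, and in the horospherical case they have a polyhedral description \cite{HKM}. These results start from the class of a subvariety, whereas we start from its tropicalization.

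Spherical tropicalization \cite{TV,KM,CU} produces a subset of $\calV$. It tells us which compactifications are suited to a subvariety, but it does not determine intersection numbers. A different refinement, by phases, is studied for $\SL_2$ in \cite{BS}. We are not aware of an earlier version of \eqref{eq_torus} for non-abelian groups.

Several ingredients of our argument come from elsewhere. Tropicalized generalized minors go back to Berenstein and Zelevinsky \cite{BZ}. Defining a tropical product by cutting with a diagonal is the method of Allermann and Rau \cite{AR}, which Fran\c{c}ois and Rau \cite{FR} extended to matroid fans. In those cases the cycle cuts out the actual diagonal, whereas $\Delta_G$ cuts out the tropicalization of a generic translate of it. Pulling classes back from flag varieties to toric varieties is also the basis of \cite{BEST}.

\begin{remark*}
Our construction of $\Delta_G$ depends on choices, and we do not claim that its weights are non-negative. By Theorem \ref{thm_A}, the product $\cdot_G$ is independent of these choices on tropicalizations of algebraic cycles. We do not know whether it is independent of them on all tropical cycles in $G^{\trop}$.
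\end{remark*}

\part{Tropical charts}

\section{Tropical cycles and toroidal compactifications}

Varieties are irreducible and reduced, and subvarieties are closed. All Chow groups have rational coefficients, and all tropical cycles have rational weights. An \emph{arc} in a $k$-variety is a $K$-point. An arc $x$ in a projective variety has a limit $\overline{x}$, which is a $k$-point. Conversely, every $k$-point is the limit of an arc that lies in any given dense open subset.

\subsection{Tropical cycles}
Let $\TT$ be a torus and $E$ the real span of its cocharacter lattice. If $P$ is a smooth projective toric variety for $\TT$ with fan $\Sigma$, we write $O_\sigma$ for the orbit of $\sigma\in\Sigma$ and $F_\sigma$ for its closure. The star $\Star_wA$ of a tropical cycle $A$ at $w\in E$ is regarded as a fan cycle in $E$. We use the following standard facts.

\begin{enumerate}
\item[(T1)] \cite{FS,Katz}, \cite[Section 6.7]{MS}. Every class $\Gamma\in A^p(P)$ defines a tropical fan cycle $C(\Gamma)$ of codimension $p$, and $C(\Gamma\Gamma')=C(\Gamma)\cdot C(\Gamma')$. If $S\subseteq\TT$ is a subvariety over $k$ whose tropicalization is a union of cones of $\Sigma$, then $\Trop(S)=C([\Sbar])$. Suppose that $w$ lies in the relative interior of $\sigma$, and that the projection $\TT\to O_\sigma$ extends to a morphism $P'\to P$ from another smooth projective toric variety for $\TT$. Then the pullback $\Gamma'$ of $\Gamma$ satisfies $C(\Gamma')=\Star_wC(\Gamma)$.

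\item[(T2)] \cite{OP}, \cite[Chapter 3]{MS}. Stable intersection commutes with taking stars. For a subvariety $Z\subseteq\TT_K$ and a rational point $w\in E$ we have $\Star_w\Trop(Z)=\Trop([\init_wZ])$. Here $\init_wZ$ is the special fiber of the closure of $t^{-w}Z$ in $\TT_\calO$.

\item[(T3)] \cite{ST}, \cite[Section 13]{Gubler}. Tropicalization commutes with products and with taking images of cycles under homomorphisms of tori.

\item[(T4)] \cite{Tevelev}, \cite[Section 14]{Gubler}. Let $U\subseteq\TT$ be a subvariety over $k$ such that $\Trop(U)$ is a union of cones of $\Sigma$. Then $\overline{U}\cap O_\sigma$ has dimension $\dim U-\dim\sigma$ if $\sigma\subseteq\Trop(U)$, and it is empty otherwise. An arc $x$ in $U$ has its limit in $O_\sigma$ if and only if $\trop(x)$ lies in the relative interior of $\sigma$.
\end{enumerate}

For a very affine variety $U$ we denote by $\TT_U$ its intrinsic torus, whose character lattice is $k[U]^\times/k^\times$, and by $E_U$ the corresponding vector space. We have $\TT_{U\times U'}=\TT_U\times\TT_{U'}$.

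\subsection{Toroidal compactifications}\label{subsec_toroidal}
Let $X$ be a spherical homogeneous space for a connected reductive group $H$. By a \emph{compactification} of $X$ we always mean a smooth projective toroidal $H$-equivariant one. We refer to \cite{Timashev} for the following facts.

A compactification $\Xbar$ is given by a smooth fan that subdivides the valuation cone of $X$. Its boundary has simple normal crossings. Every orbit closure is the transversal intersection of the boundary divisors containing it. The orders of these divisors along an arc are the coordinates of its spherical tropicalization.

A \emph{refinement} $X'\to\Xbar$ is a compactification given by a finer fan. Locally it is obtained by adjoining Laurent monomials in the equations of the boundary divisors, and each of its orbits is a torus torsor over an orbit of $\Xbar$. Every equivariant morphism from $X$ to a projective $H$-scheme extends to some refinement of $\Xbar$.

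The next lemma is due to De Concini and Procesi \cite{DP}; see also \cite{TV}. We recall the argument.

\begin{lemma}\label{lem_proper}
Let $Y\subseteq X$ be a subvariety of codimension $p$. Then $\Xbar$ has a refinement $X'$ in which the closure $\Ybar$ meets every orbit in codimension at least $p$. For every morphism from a $k$-variety $S$ to $X'$ and generic $g\in H$, the preimage of $g\Ybar$ has codimension at least $p$ in $S$.
\end{lemma}

\begin{proof}
Choose a projective variety $\overline{H}$ that contains $H$ as a dense open subset and to which left multiplication extends. The closure of $\{(h,hy)\mid h\in H,\ y\in Y\}$ in $\overline{H}\times X$ is $H$-stable, hence flat over $X$. It defines an equivariant morphism from $X$ to a Hilbert scheme of $\overline{H}$, and this extends to a refinement $X'$. The closure in $\overline{H}\times X'$ is then flat over $X'$. So $\{h\in H\mid h^{-1}x\in\Ybar\}$ has codimension at least $p$ for every $x\in X'$, which is the first claim. The second follows from Kleiman's theorem \cite{Kleiman}, applied to each orbit.
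\end{proof}

\section{Adapted charts}

\subsection{The definition}
Let $U$ be very affine and $F$ a projective variety. We call a morphism $f\colon U\to F$ \emph{monomial} if $\Pic(F)_\Q$ is spanned by finitely many ample line bundles of the following kind: the bundle is generated by finitely many sections, and the ratios of those sections that do not vanish identically on $U$ are units on $U$.

\begin{definition}\label{def_adapted}
Let $\Xbar$ be a compactification of a spherical homogeneous space $X$. A dense very affine open subset $U\subseteq X$ is \emph{adapted} to $\Xbar$ if the following two conditions hold.
\begin{enumerate}
\item[(A1)] The inclusion $U\to\Xbar$ is monomial.
\item[(A2)] For every orbit $O\subseteq\Xbar$, with closure $V$, there are a partial flag variety $F$ of some reductive group and a morphism $q\colon V\to F$ such that $A^*(F)\to A^*(O)$ is surjective. Moreover, let $\widetilde{F}\to F$ be the full flag variety. Then there are finitely many monomial morphisms $f_j\colon U\to\widetilde{F}$ and rational polyhedral cones $\Omega_j$ covering $E_U$ such that
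\[
\overline{f_j(x)}\ \text{ lies over }\ q(\overline{x})
\]
for every arc $x$ in $U$ with $\trop(x)\in\Omega_j$ and $\overline{x}\in V$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem_product}
If $U_i$ is adapted to $\Xbar_i$ for $i=1,2$, then $U_1\times U_2$ is adapted to $\Xbar_1\times\Xbar_2$.
\end{lemma}

\begin{proof}
Take the products of all the data. The projective varieties involved are smooth and rational, so the Picard group of a product is the sum of the Picard groups. The map $A^*(O_1)\otimes A^*(O_2)\to A^*(O_1\times O_2)$ is surjective, because the Chow groups of a spherical variety are spanned by the closures of its Borel orbits \cite{FMSS}.
\end{proof}

\subsection{Generalized minors}\label{subsec_minors}
We now consider $X=G$ and $H=G\times G$. The valuation cone $\calV$ is the antidominant Weyl chamber. By the Cartan decomposition, every $x\in G(K)$ can be written as
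\[
x=k_1t^\lambda k_2\qquad\text{with }k_1,k_2\in G(\calO)\text{ and }\lambda\in\calV,
\]
and $\lambda$ is the spherical tropicalization of $x$. Let $Q_\lambda\supseteq B$ and $Q_\lambda^-\supseteq B^-$ be the opposite parabolic subgroups whose common Levi subgroup is the centralizer of $\lambda$.

For a dominant weight $\chi$, let $e_\chi$ be a highest weight vector of the irreducible representation $V_\chi$. Let $e_\chi^*$ be the linear form that takes the value $1$ on $e_\chi$ and vanishes on the other weight spaces. Choosing representatives for the elements of $W$, we obtain the \emph{generalized minors}
\[
m^\chi_{u,v}(x)=e_\chi^*(u^{-1}xv\,e_\chi),\qquad u,v\in W.
\]
The minor $m^\chi_{u,v}$ is a unit on $uB^-Bv^{-1}$. If $\chi$ is regular, it vanishes on the complement.

\begin{lemma}\label{lem_minors}
Let $x=k_1t^\lambda k_2$ be as above.
\begin{enumerate}[(i)]
\item All matrix coefficients of $x$ on $V_\chi$ have valuation at least $\langle\chi,\lambda\rangle$, and
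\[
\min_{u,v\in W}\val m^\chi_{u,v}(x)=\langle\chi,\lambda\rangle.
\]
\item Suppose that $\chi$ is regular and that the minimum is attained at $(u,v)$. Then the limit of $xvB\in G/B$ lies over $\overline{k}_1Q_\lambda$, and the limit of $B^-u^{-1}x\in B^-\backslash G$ lies over $Q_\lambda^-\overline{k}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\lambda$ is antidominant, every weight $\mu$ of $V_\chi$ satisfies $\langle\mu,\lambda\rangle\geq\langle\chi,\lambda\rangle$. Let $V'\subseteq V_\chi$ be the sum of the weight spaces for which equality holds. The endomorphism $t^{-\langle\chi,\lambda\rangle}x$ is then integral, with reduction $\overline{k}_1\circ\pi\circ\overline{k}_2$, where $\pi$ is the projection onto $V'$. This gives the inequality.

The sets $B^-Bv^{-1}$ cover $G$, so we may choose $v$ with $\overline{k}_2v\in B^-B$. Then the vector $y=\overline{k}_1\pi\overline{k}_2v\,e_\chi$ is non-zero. Being a limit of points of the closed orbit $G\cdot[e_\chi]\subseteq\PP(V_\chi)$, the point $[y]$ lies in this orbit. The sets $uB^-B$ also cover $G$, so $e_\chi^*(u^{-1}y)\neq0$ for some $u$. This proves (i).

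In the situation of (ii), the vector $y=\overline{k}_1\pi\overline{k}_2v\,e_\chi$ is non-zero, and $[y]$ is the limit of $xvB$ in $G/B\subseteq\PP(V_\chi)$. The first assertion follows because $G/B\cap\PP(V')=Q_\lambda/B$. The second is proved in the same way in the dual representation.
\end{proof}

By part (i), the spherical tropicalization of $G^\circ$ factors through a piecewise linear surjection $G^{\trop}\to\calV$. Berkovich's embedding of the building consists of norms on $k[G]$, so it lands in $(G^\circ)^{\mathrm{an}}$ and induces a map from the building to $G^{\trop}$. By \cite[Theorem D]{CU}, the composite of these two maps is the natural projection from the building to $\calV$.

\begin{proposition}\label{prop_group}
The open subset $G^\circ$ is very affine, and it is adapted to every compactification $\Gbar$ of $G$.
\end{proposition}

\begin{proof}
Suppose first that $G$ is the product of a torus and a simply connected group. By \cite[Lemma 2.12]{BFZ}, the locus where a suitable set of generalized minors does not vanish is isomorphic to a torus. So $G^\circ$ is the complement of a hypersurface in a torus, and it is very affine. In general, $G$ is the quotient of such a group $\widetilde{G}$ by a finite central subgroup. This subgroup scales all minors, so it acts on the intrinsic torus of $\widetilde{G}^\circ$ by translations. Hence $G^\circ$ is closed in the quotient torus.

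We check (A1). Since $\Pic(G)$ is finite, every ample line bundle on $\Gbar$ has a globally generated power of the form $\calO_{\Gbar}(D)$ with $D$ supported on the boundary. Its sections form a $G\times G$-submodule of $k[G]$. This is the sum of the spaces of matrix coefficients of $V_\chi$, for $\chi$ in a finite set $\Pi$. By Lemma \ref{lem_minors}(i), along every arc the minimal valuation of these sections is attained by some minor $m^\chi_{u,v}$ with $\chi\in\Pi$. So these minors already generate the line bundle, and they are units on $G^\circ$.

We check (A2), using the description of the orbits in \cite[Section 6.2]{BK}. Let $O$ be the orbit of a cone $\tau$, and let $T_\tau\subseteq T$ be the subtorus spanned by $\tau$. Let $L$ be the centralizer of $T_\tau$, and let $Q\supseteq B$ and $Q^-\supseteq B^-$ be the parabolic subgroups with Levi subgroup $L$. There is an equivariant morphism
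\[
q\colon V=\overline{O}\longrightarrow F=G/Q\times Q^-\backslash G,
\]
and the fibers of $q|_O$ are isomorphic to $L/T_\tau$. If the limit of $x=k_1t^\lambda k_2$ lies in $V$, then $Q_\lambda\subseteq Q$ and $q(\overline{x})=(\overline{k}_1Q,Q^-\overline{k}_2)$.

The homogeneous fibration $q|_O$ is trivial over every Schubert cell. The rational Chow groups of a connected linear algebraic group vanish in positive codimension. Hence $A^*(O)$ is spanned by the preimages of Schubert varieties.

Finally, fix a regular dominant weight $\chi$. For $u,v\in W$ put
\[
f_{u,v}(x)=(xvB,\,B^-u^{-1}x),\qquad
\Omega_{u,v}=\big\{w\in E_G\mid w(m^\chi_{u,v})\leq w(m^\chi_{u',v'})\text{ for all }u',v'\big\}.
\]
The ample line bundle of a regular weight $\chi'$ on $G/B$ is generated by the linear forms $e_{\chi'}^*\circ u'^{-1}$ with $u'\in W$. Their ratios pull back to ratios of minors. The same holds for $B^-\backslash G$, so $f_{u,v}$ is monomial. The condition on arcs is Lemma \ref{lem_minors}(ii).
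\end{proof}

\subsection{Spherical varieties}
In general there is no preferred chart, but adapted ones always exist.

\begin{proposition}\label{prop_spherical}
Every compactification $\Xbar$ of a spherical homogeneous space admits an adapted open subset.
\end{proposition}

\begin{proof}
Let $V$ be an orbit closure. It is smooth and projective, and $A^*(V)$ is finite dimensional by \cite{FMSS}. So $A^*(V)$ is generated by the Chern classes of finitely many globally generated vector bundles. These define a morphism $q\colon V\to F$ to a product of Grassmannians for which $q^*$ is surjective.

The variety $F$ is covered by affine spaces over which $\widetilde{F}\to F$ has a section. Choose finitely many non-zero sections $s_j$ of a sufficiently ample line bundle on $\Xbar$, without common zero, such that the affine open subsets $U_j=\{s_j\neq0\}$ have the following property: for every $V$, the set $q(V\cap U_j)$ lies in one of these affine spaces. Since $V\cap U_j$ is closed in $U_j$, the restriction of $q$ extends to a morphism from $U_j$ to that affine space. Composing with the section, we get a morphism $f_j\colon U_j\to\widetilde{F}$ that lifts $q$ on $V\cap U_j$.

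Very affine open subsets form a basis of the Zariski topology. Choose one, $U\subseteq X\cap\bigcap_jU_j$, so small that the inclusion $U\to\Xbar$ and all the $f_j$ are monomial. This only requires finitely many rational functions to be units. Let $\Omega_j$ be the cone where $w(s_i/s_j)\geq0$ for all $i$. If $\trop(x)\in\Omega_j$, then $\overline{x}\in U_j$ and $\overline{f_j(x)}=f_j(\overline{x})$. This proves (A2).
\end{proof}

\part{Intersection theory}

In this part, $X$ is a spherical homogeneous space for $H$, and $U\subseteq X$ is adapted to a compactification $\Xbar$. We write $\TT=\TT_U$ and $E=E_U$.

\section{Classes on toroidal compactifications are toric}

Given a smooth projective toric variety $P$ for $\TT$, let $\Uhat$ be the normalization of the closure of $U$ in $P$, and let $\iota\colon\Uhat\to P$ be the induced finite morphism. We make no assumption on the singularities of $\Uhat$.

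\begin{proposition}\label{prop_toric}
For every refinement $X'\to\Xbar$ there is a choice of $P$ with the following properties.
\begin{enumerate}[(i)]
\item The inclusion $U\to X'$ extends to a morphism $\nu\colon\Uhat\to X'$.
\item For every $\alpha\in A^p(X')$ there is a class $\Gamma\in A^p(P)$ such that
\[
\nu^*\alpha\cap[S]=\iota^*\Gamma\cap[S]\quad\text{in }A_*(S)
\]
for every variety $S$ with a morphism to $\Uhat$. Here $S$ may be defined over any algebraically closed extension of $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the fan.} Each line bundle that occurs in the definition of the finitely many monomial morphisms in (A1) and (A2) comes with generating sections. Let $s_0,\dots,s_n$ be those that are non-zero on $U$, and consider the function $w\mapsto\min_iw(s_i/s_0)$ on $E$. Choose the fan $\Sigma$ of $P$ so that all these functions are linear on its cones, $\Trop(U)$ is a union of cones, and for every orbit of $\Xbar$ each cone lies in some $\Omega_j$. These conditions persist under subdivision.

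Let $f\colon U\to F$ be one of the monomial morphisms. The generating sections of one of its line bundles define a finite morphism from $F$ to a projective space. Its composite with $f$ extends to a toric morphism on $P$. Since $\Uhat$ is normal, $f$ extends to $\Uhat$. Moreover, $f^*\Div(s_0)$ is the pullback of a torus invariant divisor on $P$. In particular,
\begin{equation}\label{eq_pic}
f^*\Pic(F)_\Q\subseteq\iota^*\Pic(P)_\Q.
\end{equation}

\emph{Step 2: the boundary.} Apply Step 1 to the inclusion $U\to\Xbar$. A boundary divisor $D$ of $\Xbar$ is $\Q$-linearly equivalent to a combination of the divisors $\Div(s_0)$. None of these divisors meets $U$. So a multiple of the difference is the divisor of a unit on $U$, that is, of a character of $\TT$. Thus the pullback of $D$ to $\Uhat$ is the pullback of an invariant $\Q$-divisor on $P$.

It follows that the spherical tropicalization of an arc $x$ in $U$ is a function of $\trop(x)$, and that this function is linear on the cones of $\Sigma$ in $\Trop(U)$. Subdivide $\Sigma$ so that each of these cones maps into a cone of the fan of $X'$. Near a given point of $\Uhat$, the Laurent monomials that define the corresponding chart of $X'$ then have non-negative order along all arcs. By normality they are regular, and this proves (i).

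The order of a boundary divisor $D$ of $X'$ along $x$ is again a function of $\trop(x)$. It is non-negative, and it is linear on each cone. Hence
\begin{equation}\label{eq_boundary}
\nu^*D=\iota^*\sum_rc_{D,r}F_r\qquad\text{with }c_{D,r}\in\Q_{\geq0},
\end{equation}
where $r$ runs over the rays of $\Sigma$ in $\Trop(U)$.

\emph{Step 3: generators.} Let $O'$ be an orbit of $X'$, with closure $i\colon V'\to X'$. It is a torus torsor over an orbit $O$ of $\Xbar$, so $A^*(O)\to A^*(O')$ is surjective. Let $q\colon V'\to F$ be induced by the morphism that (A2) attaches to $O$. By the localization sequence, the classes $i_*q^*a$, for all $O'$ and all homogeneous $a\in A^*(F)$, span $A^*(X')$. So we may assume that $\alpha=i_*q^*a$.

\emph{Step 4: a single toric stratum.} Let $\sigma\in\Sigma$ be a cone in $\Trop(U)$. Write $\Uhat_\sigma$ for $\iota^{-1}(F_\sigma)$ with its reduced structure, and suppose that $\nu(\Uhat_\sigma)\subseteq V'$. We claim that there is a class $\Gamma_\sigma\in A^*(P)$ with
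\begin{equation}\label{eq_stratum}
(q\circ\nu)^*a=\iota^*\Gamma_\sigma\quad\text{as operational classes on }\Uhat_\sigma.
\end{equation}

Locally $\Uhat_\sigma$ is cut out by $\dim\sigma$ equations, so its components have dimension at least $\dim U-\dim\sigma$. By (T4) and the finiteness of $\iota$, the complement of $\iota^{-1}(O_\sigma)$ in $\Uhat_\sigma$ has smaller dimension. So $\iota^{-1}(O_\sigma)$ is dense in $\Uhat_\sigma$.

Choose $j$ with $\sigma\subseteq\Omega_j$. Every $k$-point $z$ of $\iota^{-1}(O_\sigma)$ is the limit of an arc $x$ in $U$, and $\trop(x)\in\sigma$ by (T4). By (A2), the point $f_j(z)$ lies over $q(\nu(z))$. By density, $f_j\colon\Uhat_\sigma\to\widetilde{F}$ lifts $q\circ\nu$ everywhere. Now $\widetilde{F}$ is a full flag variety, so the pullback of $a$ to $\widetilde{F}$ is a polynomial in divisor classes. The claim follows from \eqref{eq_pic}.

\emph{Step 5: conclusion.} Write $V'$ as the transversal intersection of boundary divisors $D_1,\dots,D_s$. Let $S$ map to $\Uhat$; we omit pullbacks from the notation. Intersecting with pseudo-divisors \cite[Chapter 2]{Fulton} gives a class $D_1\cdots D_s\cdot[S]$ on the preimage of $V'$ in $S$. The class $\alpha\cap[S]$ is the pushforward of $q^*a\cap(D_1\cdots D_s\cdot[S])$.

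Expand this using \eqref{eq_boundary}. We find that $\alpha\cap[S]$ is the sum of the pushforwards of the classes
\[
c_{D_1,r_1}\cdots c_{D_s,r_s}\ q^*a\cap\big(F_{r_1}\cdots F_{r_s}\cdot[S]\big).
\]
Here $(r_1,\dots,r_s)$ runs over the tuples of rays, not necessarily distinct, that span a cone $\sigma$ of $\Sigma$ in $\Trop(U)$ and have all $c_{D_l,r_l}>0$. Such a term lives on the preimage of $\Uhat_\sigma$, and $\nu(\Uhat_\sigma)\subseteq V'$ by \eqref{eq_boundary}. So \eqref{eq_stratum} allows us to replace $q^*a$ by $\Gamma_\sigma$ in this term. Therefore
\[
\Gamma=\sum_{(r_1,\dots,r_s)}c_{D_1,r_1}\cdots c_{D_s,r_s}\,[F_{r_1}]\cdots[F_{r_s}]\,\Gamma_\sigma
\]
has the required property. It does not depend on $S$.
\end{proof}

\section{Tropicalization of generic translates}

\begin{theorem}\label{thm_cocycle}
Let $Y\subseteq X$ be a subvariety of codimension $p$ that is defined over $k$. There is a tropical fan cycle $C_Y$ of codimension $p$ in $E$ such that
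\[
\Trop(Z\cap gY)=C_Y\cdot\Trop(Z)
\]
for every subvariety $Z\subseteq U_K$ and generic $g\in H$. The same cycle works after replacing $k$ by any algebraically closed extension.
\end{theorem}

\begin{proof}
Choose $X'$ as in Lemma \ref{lem_proper}. Apply Proposition \ref{prop_toric} to $\alpha=[\Ybar]\in A^p(X')$, and set $C_Y=C(\Gamma)$. Let $k'$ be the field over which $g$ is defined. Since $H$ is connected and linear, $g\Ybar$ is rationally equivalent to $\Ybar$.

If $S$ maps to the smooth variety $X'$ and the preimage of $g\Ybar$ has codimension at least $p$, we write $S\cdot g\Ybar$ for the intersection cycle \cite[Chapter 8]{Fulton}. The fields $k'$ and $K$ are linearly disjoint over $k$, so $g$ is also generic over $K$. By Kleiman's theorem in characteristic $0$, the intersection $Z\cap gY$ is proper and generically transversal. Its cycle is therefore $Z\cdot g\Ybar$.

It suffices to compare the stars of the two sides at every rational point $w\in E$. After replacing $t$ by a root, we may assume that $w$ is integral and that $Z$ is defined over $k(\!(t)\!)$. Let $\sigma\in\Sigma$ contain $w$ in its relative interior.

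\emph{Step 1: a model.} Multiplication by $t^w$ extends to a morphism $\TT_{k[\![t]\!]}\to P$, whose restriction to the special fiber is the projection $\TT\to O_\sigma$. Let $\calZ$ be the closure of $t^{-w}Z$ in $\TT_{k[\![t]\!]}\times_P\Uhat$. It is flat over $k[\![t]\!]$ and maps to $X'$ through $\nu$. The first projection $\pi$ maps it finitely and birationally onto the closure of $t^{-w}Z$ in $\TT_{k[\![t]\!]}$.

Write $\sum_Sn_S[S]$ for the cycle of the special fiber of $\calZ$. Finite pushforward commutes with taking the divisor of $t$, so
\begin{equation}\label{eq_in1}
[\init_wZ]=\sum_Sn_S\,\pi_*[S].
\end{equation}

Each $S$ is a $k$-variety. By Lemma \ref{lem_proper}, the preimage of $g\Ybar$ has codimension at least $p$ in $S$. Hence, over $k'[\![t]\!]$, the cycle $\calZ\cdot g\Ybar$ has no component in the special fiber, and it is the closure of $t^{-w}(Z\cap gY)$. Intersecting with $g\Ybar$ commutes with specialization \cite[Sections 20.1 and 20.3]{Fulton}. Thus
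\begin{equation}\label{eq_in2}
[\init_w(Z\cap gY)]=\sum_Sn_S\,\pi_*(S\cdot g\Ybar).
\end{equation}

\emph{Step 2: a component of the special fiber.} Fix $S$. Choose a smooth projective toric variety $P'$ for $\TT$ such that $\TT\to O_\sigma$ extends to $P'\to P$. We also require that the tropicalizations of $\pi(S)$ and of the components of $\pi_*(S\cdot g\Ybar)$ are unions of cones of its fan. Let $\Gamma'$ be the pullback of $\Gamma$ to $P'$, and let $\Sbar$ be the closure of $S$ in $P'\times_P\Uhat$.

The variety $\Sbar$ is projective and defined over $k$. Apply Lemma \ref{lem_proper} to the components of $\Sbar\setminus S$. It shows that no component of $\Sbar\cdot g\Ybar$ lies in $\Sbar\setminus S$. So the closure of $S\cdot g\Ybar$ represents the class
\[
\nu^*\alpha\cap[\Sbar]=\iota^*\Gamma\cap[\Sbar]=\Gamma'\cap[\Sbar].
\]
Push this forward to $P'$. We find that the closure of $\pi_*(S\cdot g\Ybar)$ is rationally equivalent to the product of $\Gamma'$ with the closure of $\pi_*[S]$. By (T1), this says that
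\begin{equation}\label{eq_component}
\Trop\big(\pi_*(S\cdot g\Ybar)\big)=\Star_wC_Y\cdot\Trop\big(\pi_*[S]\big).
\end{equation}

Multiply \eqref{eq_component} by $n_S$ and sum over $S$. By \eqref{eq_in1}, \eqref{eq_in2} and (T2), we obtain
\[
\Star_w\Trop(Z\cap gY)=\Star_wC_Y\cdot\Star_w\Trop(Z)=\Star_w\big(C_Y\cdot\Trop(Z)\big).
\]
The choices of $X'$, $P$ and $\Gamma$ remain valid over any algebraically closed extension of $k$, which gives the last assertion.
\end{proof}

\section{The diagonal and the group law}

In Theorem \ref{thm_cocycle} the cycle $C_Y$ depends on a compactification chosen for $Y$, and $Y$ has constant coefficients. Passing to the diagonal removes both restrictions.

\begin{proof}[Proof of Theorem \ref{thm_A} and of the implication (i)$\Rightarrow$(ii) in Theorem \ref{thm_D}]
Let $U\subseteq X$ be adapted to a compactification, as provided by Proposition \ref{prop_spherical}. For $X=G$ we take $U=G^\circ$, by Proposition \ref{prop_group}. By Lemma \ref{lem_product}, Theorem \ref{thm_cocycle} applies to the open subset $U\times U$ of the spherical $H\times H$-space $X\times X$. Let $\Delta_X$ be the cycle it attaches to the diagonal.

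A generic translate of the diagonal has the form $D_g=\{(y,z)\mid y=gz\}$ with $g\in H$ generic. Put $Y^\circ=Y\cap U$ and $Z^\circ=Z\cap U$. Then
\[
\Trop\big((Y^\circ\times Z^\circ)\cap D_g\big)=\Delta_X\cdot\big(\Trop(Y)\times\Trop(Z)\big).
\]
The first projection maps $(Y^\circ\times Z^\circ)\cap D_g$ isomorphically onto $Y^\circ\cap gZ^\circ$. This is dense in $Y\cap gZ$, by Kleiman's theorem applied to $Y\setminus Y^\circ$ and to $Z\setminus Z^\circ$. Now apply (T3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_B}]
The second assertion follows from Theorem \ref{thm_A} by taking degrees.

By \cite[Section 6]{DP}, the ring $C^*(G)$ is the direct limit of the integral Chow rings of the compactifications of $G$. The class of $Z$ is represented by its closure in any $X'$ as in Lemma \ref{lem_proper}. The proof of Theorem \ref{thm_cocycle} gives $\Trop^{\mathrm{gen}}(Z)=C(\Gamma)\cdot G^{\trop}$ for any $\Gamma$ that Proposition \ref{prop_toric} attaches to this class, and we may choose $\Gamma$ to depend linearly on the class. So $\Trop^{\mathrm{gen}}$ is well defined on $C^*(G)$.

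Now apply Theorem \ref{thm_A}, over an extension of $k$, to generic translates of $Y$ and $Z$. We get
\[
\Trop^{\mathrm{gen}}(Y)\cdot_G\Trop^{\mathrm{gen}}(Z)=\Trop^{\mathrm{gen}}(Y\cap gZh),
\]
so the map is multiplicative. In particular, $\Trop^{\mathrm{gen}}(Y)$ determines all intersection numbers of $Y$ with general translates. Hence the map is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
Let $M_G$ be the cycle that Theorem \ref{thm_cocycle} attaches to the graph of multiplication in $G^3$. A generic translate of this graph is the graph of $(y,z)\mapsto g_1yg_2zg_3$ with $g_1,g_2,g_3$ generic. Its intersection with $Y^\circ\times Z^\circ\times G^\circ$ projects isomorphically onto a dense open subset of $Y\times Z$. Applying (T3) to the third projection gives (i).

For (ii), let $C_\xi$ be the cycle attached to the graph of $\xi$ in $G_1\times G_2$. A generic translate of this graph is the graph of $y\mapsto g\xi(y)h$, and we conclude in the same way.
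\end{proof}

\part{Complements and examples}

\section{Non-spherical homogeneous spaces}

\begin{proof}[Proof of the implication (ii)$\Rightarrow$(i) in Theorem \ref{thm_D}]
Let $Y\subseteq X$ be a curve over $k$ that meets $U$. Let $p_1,\dots,p_n$ be the points of its smooth projective model that do not map to $X$. For generic $g\in H$, the formula
\[
v_{p_i}(\varphi)=\ord_{p_i}(g\cdot\varphi)
\]
defines a discrete valuation on $k(X)$. Consider the homomorphism $v_Y=\sum_iv_{p_i}\colon k(X)^\times\to\Z$.

A principal divisor on a projective curve has degree zero. So $-v_Y(\varphi)$ is the intersection number in $X$ of $Y$ with $g\Div(\varphi)$. Translating $\varphi$ by an element of $H(k)$ does not change this number, so we may assume that all components of $\Div(\varphi)$ meet $U$. Then (ii) shows that $v_Y$ depends only on $\Trop(Y)$.

There are only countably many rational fans with integer weights. Hence there are only countably many homomorphisms $v_Y$. Inequivalent non-trivial valuations are linearly independent, by weak approximation. So $v_Y$ determines the equivalence classes of its non-trivial summands, and only countably many classes of valuations $v_p$ occur as $Y$ varies.

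Suppose that $X$ is not spherical. By Akhiezer's theorem \cite{Akhiezer}, it has an equivariant embedding with infinitely many orbits. Some irreducible $H$-stable subvariety of this embedding then has no dense orbit. As $k$ is uncountable, it contains uncountably many orbits. For every boundary orbit $O$, choose a curve that meets $U$ and passes through a point of $O$. This gives a valuation $v_p$ whose center is $\overline{O}$. We obtain uncountably many inequivalent valuations, which is a contradiction.
\end{proof}

A non-abelian reductive group is not spherical under left multiplication alone. So, over an uncountable field, the two-sided translations in Theorem \ref{thm_A} cannot be replaced by one-sided ones, whichever very affine open subset is used.

\section{Examples}

\begin{example}[Hypersurfaces]\label{ex_hyp}
Let $Y\subseteq G$ be an irreducible hypersurface with reduced equation $\varphi\in k[G]$. Let $\Pi$ be the set of those $\chi$ for which $\varphi$ has a non-zero component among the matrix coefficients of $V_\chi$. The two-sided translates of $\varphi$ span the sum of these spaces of matrix coefficients.

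Take a compactification on whose cones the function $\min_{\chi\in\Pi}\langle\chi,\cdot\rangle$ is linear. On it the translates of $\varphi$ generate a line bundle. Hence $\Ybar$ contains no orbit and represents this line bundle. By Lemma \ref{lem_minors}, the minors $m^\chi_{u,v}$ with $\chi\in\Pi$ generate it as well. So we may take for $C_Y$ the tropical hypersurface of
\[
w\longmapsto\min\big\{w(m^\chi_{u,v})\mid\chi\in\Pi,\ u,v\in W\big\}.
\]
Intersecting $G^{\trop}$ with $\dim G$ such tropical hypersurfaces gives the number that Kazarnovskii \cite{Kaz} expressed as an integral over a weight polytope.
\end{example}

\begin{example}[$\SL_2$]
Write $a,b,c,d$ for the matrix entries. Then $\SL_2^{\trop}\subseteq\R^4$ is the tropical hypersurface of $ad-bc-1$. It consists of three half-spaces glued along the plane $w_a+w_d=w_b+w_c=0$. The map to the Weyl chamber is $\min(w_a,w_b,w_c,w_d)$.

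Let $Y$ be the surface $ad=2$, and let $Z=Tx$ be the coset of the diagonal torus through a point $x\in G^\circ(k)\setminus Y$. Then $Y$ and $Z$ are disjoint. The cycle $\Trop(Y)$ is the above plane, and $\Trop(Z)$ is the line spanned by $(1,1,-1,-1)$ inside it.

By Example \ref{ex_hyp}, we may take for $C_Y$ the tropical hypersurface of $\min(0,2w_a,2w_b,2w_c,2w_d)$. This function has slope $-2$ on both rays of $\Trop(Z)$. So $\Trop(Z)\cdot_G\Trop(Y)$ is the origin with multiplicity $4$. Indeed, a generic translate of the quadric $Y$ meets the conic $Z$ in four points.
\end{example}

\begin{example}[$\GL_n$]
Here $G^\circ$ is the set of matrices all of whose minors are non-zero. Sending a matrix to its graph identifies $\GL_n^{\trop}$ with the tropical Grassmannian of $n$-planes in $2n$-space \cite{SS}. Its points are realizable valuated bimatroids in the sense of Murota \cite{Murota}.

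Theorem \ref{thm_A} now reads as follows. Suppose that, for each of two families $Y$ and $Z$ of invertible matrices meeting $G^\circ$, we know the weighted complex of valuated bimatroids that its members realize. Then we know the weighted complex realized by the members of $Y\cap gZh$. In particular, we know which elementary divisors occur in $Y\cap gZh$ and, when this intersection is finite, how often.
\end{example}

\end{document}
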